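\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\ppt}{ppt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
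\numberwithin{equation}{section}

\title[Perfectoid pure thresholds in bounded embedding dimension]
{Perfectoid pure thresholds of singularities of bounded embedding dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the perfectoid pure threshold of $p$ is rational for every perfectoid pure quasi-Gorenstein complete local ring with algebraically closed residue field.
When the embedding dimension is bounded, these thresholds satisfy the ascending chain condition and have only rational accumulation points.
The rings need not be complete intersections, Cohen--Macaulay, or normal.
We obtain the same results for plus-pure thresholds of $p$ on pairs of bounded index.
The proofs rest on a finiteness theorem for the local cohomology of prismatic crystals.
\end{abstract}

\maketitle

\section{Introduction}

Perfectoid rings provide a substitute for the Frobenius morphism in mixed characteristic.
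They have led to analogues of $F$-regular singularities \cite{MS}, \cite{Bha} and of $F$-pure singularities \cite{BMP}.
A local ring $R$ of residue characteristic $p$ is \emph{perfectoid pure} if it admits a pure map to a perfectoid ring.
Its \emph{perfectoid pure threshold} $\ppt(R,p)$, introduced in \cite{YosA}, is the supremum of the numbers $a/p^e$ for which
\[
R\to B,\qquad 1\mapsto p^{a/p^e}
\]
is pure for some perfectoid $R$-algebra $B$ containing a $p^e$-th root of $p$.

In characteristic $p$, the $F$-pure thresholds of hypersurfaces are rational \cite{BMS}, \cite{KLZ}.
Sato \cite{Sato} proved the ascending chain condition (ACC) for $F$-pure thresholds on singular rings of bounded embedding dimension and bounded index.
It is natural to ask whether $\ppt(R,p)$ behaves in the same way.
Yoshikawa and Takamatsu--Yoshikawa answered this for two classes of rings.

\begin{theorem}[{\cite[Theorem C]{YosB}, \cite[Theorem A]{TY}}]\label{known}
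The numbers $\ppt(R,p)$ are rational and satisfy the ACC when $R$ runs through
\begin{itemize}
\item the regular local rings of a fixed dimension with $R/pR$ $F$-finite, or
\item the $W(k)$-lifts of rational double points over an algebraically closed field $k$.
\end{itemize}
\end{theorem}

\noindent
The first case is a reduction to characteristic $p$, and the second is a computation based on the classification of rational double points.
Neither method is available for a general singularity.

In this paper, we answer the question for all quasi-Gorenstein singularities of bounded embedding dimension.
Here a local ring $(R,\m)$ of dimension $d$ is \emph{quasi-Gorenstein} if $H^d_\m(R)$ is an injective hull of the residue field.
Throughout, $p$ is a fixed prime, and \emph{complete local rings are Noetherian, with algebraically closed residue field of characteristic $p$}.
The residue field may vary.

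\begin{theoremA}\label{thmA}
Fix $N\ge1$.
Let $\Sigma_N$ be the set of numbers $\ppt(R,p)$, where $R$ is a $p$-torsion free, perfectoid pure, quasi-Gorenstein complete local ring of embedding dimension at most $N$.
Then $\Sigma_N$ satisfies the ACC, and its closure in $\mathbb R$ consists of rational numbers.
\end{theoremA}

\noindent
In particular, the theorem applies to the perfectoid pure $W(k)$-lifts of any Gorenstein singularity.
For complete intersections, it proves the conjecture of \cite[\S2.4]{TY} that the quasi-$F$-split multi-height is pre-periodic (Corollary~\ref{multi}).

The method also applies to the plus-pure threshold of \cite{CPQ}, and to pairs.
Let $R$ be a normal complete local domain of mixed characteristic with absolute integral closure $R^+$.
For an effective $\Q$-divisor $\Delta$, let $R^+(\Delta)$ be the module of sections of the pullback of $\Delta$.
We call $(R,\Delta)$ \emph{$+$-regular} if $R\to R^+(\Delta)$ is pure.
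For $0\ne f\in\m$, we then put
\[
\ppt_+(R,\Delta;f):=\sup\{\lambda\in\Q_{\ge0}\mid R\to R^+(\Delta),\ 1\mapsto f^\lambda,\text{ is pure}\}.
\]

\begin{theoremA}\label{thmB}
Fix $N,r\ge1$.
Let $(R,\Delta)$ run through the $+$-regular pairs such that $R$ has embedding dimension at most $N$ and $r(K_R+\Delta)$ is Cartier.
\begin{enumerate}
\item The set of numbers $\ppt_+(R,\Delta;p)$ satisfies the ACC, and its closure consists of rational numbers.
\item For every $c\in\Q_{>0}$, there is $\varepsilon>0$, depending only on $p,N,r,c$, such that $\ppt_+(R,\Delta;f)\notin(c-\varepsilon,c)$ for all $(R,\Delta)$ and all $f$.
\end{enumerate}
\end{theoremA}

In characteristic $p$, such results depend on the fact that Frobenius acts on the Artinian module $H^d_\m(R)$.
In mixed characteristic, Frobenius acts on the local cohomology of prismatic cohomology, which is far from being an Artinian module.
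We show that, after passing to a regular hypercover, it is Artinian \emph{as a crystal} (Section~\ref{sec:crystals}).
The main input is the $F$-smoothness of regular rings, due to Bhatt and Mathew \cite{BM}.

This finiteness passes to quotients, so it controls the threshold of a class in \emph{any} Frobenius module to which the crystal maps (Section~\ref{sec:thresholds}).
We need this generality in Section~\ref{sec:acc}.
There we take ultraproducts, as in \cite{BMS} and \cite{Sato}, but we have no way to identify the limit of the thresholds with the threshold of the limit ring.

\section{Artinian crystals}\label{sec:crystals}

\begin{notation}\label{setup}
Let $(R,\m,k)$ be a complete local ring, and choose $x_1,\dots,x_n$ with $\m=(p,x_1,\dots,x_n)$.
We allow $R$ to be non-reduced and to have $p$-torsion.
Put
\[
A:=W(k)[t,x_1,\dots,x_n]^\wedge_{(p,t)},\qquad \xi:=t-p,\qquad \n:=(p,t,x_1,\dots,x_n).
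\]
We give $A$ the Frobenius lift with $\phi(t)=t^p$ and $\phi(x_j)=x_j^p$.
Then $(A,\xi)$ is a bounded prism, $\overline A:=A/\xi$ is the $p$-completed polynomial ring over $W(k)$, and $R$ is an $\overline A$-algebra.
Let $A_\infty$ be the completed perfection of $A$.
For a module $V$ and a scalar $a$, we write $V[a]$ for the kernel of $a$ on $V$.

A \emph{perfectoid $R$-algebra with roots} is a perfectoid $R$-algebra $B$ together with compatible $p$-power roots of $p,x_1,\dots,x_n$.
These roots define a map $A_\infty\to\Ainf(B)$, and $B=\Ainf(B)/\xi$.
The ring $R\widehat\otimes_{\overline A}(A_\infty/\xi)$ is semiperfectoid.
Its perfectoidization $S_R$ is therefore the initial perfectoid $R$-algebra with roots \cite[Corollary 7.3]{BS}.
\end{notation}

\subsection{Regular hypercovers}

In this subsection, we construct the hypercovers used later.
The limit rings in Section~\ref{sec:acc} need not come from schemes of finite type over a discrete valuation ring.
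We therefore combine de Jong's method, in the form given by Temkin, with Gabber's partial algebraization argument \cite[Exp.~V]{ILO}.

\begin{lemma}\label{alteration}
Every projective $R$-scheme admits a projective surjection from a regular scheme.
\end{lemma}

\begin{proof}
An integral Noetherian scheme $X$ is \emph{universally resolvable} if, for every alteration $Y\to X$ and every closed $Z\subsetneq Y$, there is a projective alteration $Y'\to Y$ such that $Y'$ is regular and the preimage of $Z$ is a simple normal crossing divisor.
An integral scheme that is dominant and of finite type over an excellent universally resolvable scheme is universally resolvable (\cite[Theorem 4.3.1]{Tem}, applied to the set of all primes).
Thus it suffices to prove that $\Spec D$ is universally resolvable for every complete local domain $D$.
We argue by induction on $\dim D$.
For $\dim D\le1$, we take normalizations.

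Assume $\dim D\ge2$, and let $Y$ and $Z$ be given.
By Gabber's refinements of the Cohen structure theorem \cite[Exp.~IV, Th\'eor\`emes 2.1.1 and 4.2.2]{ILO}, there is a finite normal extension $D_1$ of $D$ with the following properties:
\begin{itemize}
\item its fraction field contains the function field of $Y$;
\item it is a finite extension of a power series ring $E$ over $\mathcal O$, where $\mathcal O$ is $k$ or a complete discrete valuation ring;
\item it is \'etale over $E$ at the prime $\pi E$, where $\pi$ generates the maximal ideal of $\mathcal O$ (so $\pi=0$ if $\mathcal O=k$).
\end{itemize}
Every modification of $\Spec D_1$ is dominated by a blow-up.
Hence there is an ideal $J\neq0$ of $D_1$ whose blow-up maps to $Y$, in such a way that the preimage of $Z$ is the support of an effective Cartier divisor lying over $V(J)$.
It is enough to find a regular projective alteration of $\Spec D_1$ on which $J$ becomes invertible with simple normal crossing support.

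Write $J=J'\cap J''$, where $J''$ collects the primary components at minimal primes of $\pi D_1$ and $J'$ collects the others.
There is a non-unit $h\in (E\cap J')\setminus\pi E$ such that $D_1[1/h]$ is \'etale over $E[1/h]$.
After a change of variables and Weierstrass preparation, we have $E=E_0[[y]]$, and $h\in E_0[y]$ is a distinguished polynomial.
Let $E^{\mathrm{hen}}$ be the henselization of $E_0[y]$ at the origin.
Its $h$-adic completion is $E$.
By Elkik's theorem \cite[Th\'eor\`eme 5]{Elk}, finite algebras that are \'etale away from $h$ descend along $E^{\mathrm{hen}}\to E$.
Thus $D_1=D_2\otimes_{E^{\mathrm{hen}}}E$ for a finite $E^{\mathrm{hen}}$-algebra $D_2$, which is normal and local.

The ideal $J'$ is extended from $D_2$, since it contains $h$.
Excellent henselian local domains are analytically irreducible, so the minimal primes of $\pi D_2$ remain prime in $D_1$.
Hence $J''$, which is an intersection of their symbolic powers, is also extended from $D_2$.
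By spreading out, we obtain a domain $D_3\supset E_0$ of finite type over $E_0$, a regular morphism $\Spec D_1\to\Spec D_3$, and an ideal of $D_3$ that extends to $J$.
Since $\dim E_0<\dim D$, the scheme $\Spec D_3$ is universally resolvable.
The required alteration therefore exists over $D_3$.
We pull it back to $D_1$ and take a connected component.
\end{proof}

By Lemma~\ref{alteration} and the construction in \cite[\S6.2]{Del}, there is a proper hypercover $Y_\bullet\to\Spec R$ whose terms are regular and projective over $R$.
We call it a \emph{regular hypercover}.
Components of characteristic $p$ are allowed.

\subsection{Torsion crystals}

In this subsection, we give criteria for a crystal to be Artinian.

The prism $(A,\xi)$ covers the final object of the absolute prismatic site of $\overline A$.
Let $A^{(\bullet)}$ be its \v Cech nerve, with the two maps $p_1,p_2\colon A\to A^{(1)}$.
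These are $(p,\xi)$-completely faithfully flat, commute with $\phi$, and agree modulo $\xi$.
We have $p_2(\xi)=w\,p_1(\xi)$ for a unit $w$.

We recall the description of the Hodge--Tate stack of $\overline A$ (see \cite[Example 9.1]{BLb} and \cite[\S3]{AHLB}).
The ring $A^{(1)}/\xi$ is the $p$-completed divided power polynomial ring over $\overline A$ in
\[
T:=w-1,\qquad X_j:=(p_2(x_j)-p_1(x_j))/p_1(\xi).
\]
In particular, $w^p\equiv1$ modulo $(p,\xi)$.
The cosimplicial ring $A^{(\bullet)}\otimes_Ak$ is the ring of functions on the nerve of the $k$-group scheme
\[
G=(\mathbb G_a^\sharp)^n\rtimes\mathbb G_m^\sharp,\qquad (X,w)(X',w')=(X+wX',ww').
\]
Here $\sharp$ denotes the divided power hull of the identity.

\begin{definition}
A \emph{crystal} is an $\n$-power torsion $A$-module $V$ with a descent datum $p_2^*V\simeq p_1^*V$.
We identify these two modules and write $p_1,p_2$ for the two maps from $V$ to it.
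An \emph{$F$-crystal} is a crystal with a $\phi$-semilinear endomorphism $\phi$ compatible with the descent datum.
An element $v\in V$ has \emph{weight $j$} if $p_2(v)=w^jp_1(v)$.
\end{definition}

By flatness, crystals form an abelian category.
A crystal is \emph{Artinian} if its subcrystals satisfy the descending chain condition.
Twisting the descent datum by a power of $w$ does not change the subcrystals.
Crystals killed by $\n$ are the same as representations of $G$.

\begin{lemma}\label{reps}
Let $V$ be a representation of $G$.
If $H^0(G,V\otimes w^j)$ is finite dimensional for all $j$, then $V$ is Artinian.
If $V$ is Artinian, then $H^a(G,V\otimes w^j)$ is finite dimensional for all $a$ and $j$.
\end{lemma}

\begin{proof}
A subrepresentation of the regular representation $\mathcal O(G)$ is stable under the invariant derivations $w\partial_{X_j}$ and $w\partial_T$.
Hence it is stable under
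\[
(w\partial_{X_j})^p=\partial_{X_j}^p,\qquad (w\partial_T)^p-w\partial_T=\partial_T^p.
\]
Over the polynomial ring in these $n+1$ operators, $\mathcal O(G)$ is a finite direct sum of injective hulls of $k$.
Thus $\mathcal O(G)$ is an Artinian representation.

The group $\mathbb G_a^\sharp$ is unipotent, and $\mathbb G_m^\sharp\simeq\mu_p\times\mathbb G_a^\sharp$ over $k$ \cite[Lemma 3.5.18]{BLa}.
Therefore the simple representations are the characters $w^j$ with $j\in\Z/p$.
The first hypothesis thus says that $V$ has finite dimensional socle.
Since $\mathcal O(G)$ is injective, $V$ then embeds into a finite power of $\mathcal O(G)$, and so it is Artinian.
Conversely, repeating this embedding resolves any Artinian representation by finite powers of $\mathcal O(G)$.
This proves the second assertion.
\end{proof}

The next lemma is Melkersson's criterion \cite{Mel} in the category of crystals.

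\begin{lemma}\label{melk}
Let $V$ be a crystal and $a\in\n$.
Assume that multiplication by $a$ is a morphism from $V$ to a twist of $V$.
If $V[a]$ is Artinian, then so is $V$.
\end{lemma}

\begin{proof}
Let $V_1\supseteq V_2\supseteq\cdots$ be subcrystals.
The subcrystals $a^s(V_m[a^{s+1}])$ of $V[a]$ decrease in both $m$ and $s$.
They stabilize along the diagonal $m=s$, and also for each of the finitely many smaller values of $s$.
Hence, for $m\gg0$, they are independent of $m$ for all $s$ simultaneously.
By induction on $s$, the same holds for $V_m[a^s]$, and therefore for $V_m$.
\end{proof}

\begin{lemma}\label{weights}
Let $V$ be an Artinian crystal killed by $(p,t)$.
If $V$ is generated as an $A$-module by elements having a weight, then $V$ is an Artinian $A$-module.
\end{lemma}

\begin{proof}
The maps $p_1$ and $p_2$ agree modulo $(p,\xi)=(p,t)$.
Hence the elements of weight $j$ form an $A$-submodule $V_j$, and every $A$-submodule of $V_j$ is a subcrystal.
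So $V_j$ is an Artinian module.
Since $w^p\equiv1$, we have $V=V_0+\dots+V_{p-1}$.
\end{proof}

\subsection{The finiteness theorem}

In this subsection, we show that the local cohomology of $\Ainf(S_R)$ is the perfection of an Artinian $F$-crystal.

For a regular projective $R$-scheme $Y$, let $K(Y)$ be the derived prismatic cohomology of its $p$-adic completion relative to $(A,\xi)$.
By base change, both pullbacks of $K(Y)$ to $A^{(1)}$ are the prismatic cohomology of $Y\times_{\overline A}(A^{(1)}/\xi)$ relative to $A^{(1)}$.
Since $p_1(\n)$ and $p_2(\n)$ generate the same ideal, each $H^b_\n(K(Y))$ is an $F$-crystal.

The morphism $Y\to\Spec W(k)[[x_1,\dots,x_n]]$ is a local complete intersection, and $\overline A\to W(k)[[x_1,\dots,x_n]]$ is flat and relatively perfect modulo $p$.
Hence $L_{Y/\overline A}$ is perfect of amplitude $[-1,0]$ after derived reduction modulo $p$.
By the Hodge--Tate comparison, $K(Y)$ is bounded below, with a bound independent of $Y$.

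\begin{theorem}\label{artinian}
For every regular projective $R$-scheme $Y$ and every $b$, the crystal $H^b_\n(K(Y))$ is Artinian.
\end{theorem}

\begin{proof}
Put $L:=K(Y)\otimes^L_Ak$, and let $\mathrm{HT}(Y)\{j\}$ be the $j$-th twist of the absolute Hodge--Tate cohomology of $Y$.
For $Y$, both relative and absolute prismatic cohomology are computed on the corresponding sites \cite[Theorems 4.3.6 and 4.4.7]{BLa}.
Descent along $A^{(\bullet)}$ therefore gives a spectral sequence
\begin{equation}\label{ss}
E_2^{a,b}=H^a(G,H^b(L)\otimes w^j)\ \Longrightarrow\ H^{a+b}(\mathrm{HT}(Y)\{j\}\otimes^L_{\overline A}k),
\end{equation}
where the character $w$ corresponds to the line $(\xi)\otimes_Ak$.
The abutment is the cohomology of $G$ with coefficients in $L\otimes w^j$.
Hence it depends only on $j$ modulo $p$.

We claim that the abutment is finite dimensional in each degree.
Let $\mathcal N^j(Y)$ be the $j$-th graded piece of the Nygaard filtration on absolute prismatic cohomology.
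Regular rings are $F$-smooth \cite[Theorem 4.15]{BM}.
This implies that, on affine opens, the fibre of the $\mathcal O_Y$-linear divided Frobenius
\[
\mathcal N^j\to\mathrm{HT}\{j\}
\]
has $p$-complete Tor-amplitude in degrees $\ge j+2$.
Thus, in any fixed degree, $\mathcal N^j(Y)\otimes^L_{\overline A}k$ and $\mathrm{HT}(Y)\{j\}\otimes^L_{\overline A}k$ have the same cohomology for $j\gg0$.
By \cite[Remark 5.5.8]{BLa}, $\mathcal N^j$ has a finite filtration whose graded pieces are shifts of the $p$-completions of $\bigwedge^sL_{Y/\Z}$ with $s\le j$.
These complexes are perfect modulo $p$, and $Y$ is proper over $R$.
The claim follows.

We now prove by induction on $b$ that $H^b(L)$ is Artinian.
This holds for $b\ll0$.
If it holds in degrees less than $b$, then the corresponding rows of \eqref{ss} are finite dimensional by Lemma~\ref{reps}.
By the claim, $E_2^{0,b}$ is then finite dimensional for every $j$.
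Hence $H^b(L)$ is Artinian, again by Lemma~\ref{reps}.

Finally, put
\[
(a_1,\dots,a_{n+2}):=(\xi,p,x_1,\dots,x_n),\qquad K_s:=K(Y)\otimes^L_AA/(a_1,\dots,a_s).
\]
Each $H^b_\n(K_{s-1})$ is a crystal, and multiplication by $a_s$ is a morphism of crystals, up to a twist when $s=1$.
Up to the same twist, its kernel is a quotient of $H^{b-1}_\n(K_s)$.
Since $K_{n+2}=L$ and $K_0=K(Y)$, the theorem follows from Lemma~\ref{melk} by descending induction on $s$.
\end{proof}

For a complex $K$ of $A$-modules, we write $\partial\colon H^{b-1}_\n(K/\xi)\to H^b_\n(K)$ for the connecting map of multiplication by $\xi$.

\begin{theorem}\label{model}
There are Artinian $F$-crystals $V^b$ and $A$-linear $\phi$-equivariant maps
\[
\iota\colon V^b\to H^b_\n(\Ainf(S_R))
\]
with the following properties.
\begin{enumerate}
\item The map $\iota$ induces an isomorphism $\varinjlim_\phi V^b\simeq H^b_\n(\Ainf(S_R))$.
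\item For every $\eta\in H^{b-1}_\m(R)$, there is $v\in V^b$ of weight $-1$ with $\iota(v)=\partial\eta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a regular hypercover $Y_\bullet\to\Spec R$, and put
\[
K_R:=\Tot K(Y_\bullet),\qquad V^b:=H^b_\n(K_R).
\]
The complexes $\RG_\n K(Y_a)$ are uniformly bounded below.
Their totalization is $\RG_\n K_R$, and it commutes with flat base change and with filtered colimits.
Thus $V^b$ is an $F$-crystal.
It has a finite filtration by subquotients of the crystals $H^{b-a}_\n(K(Y_a))$, so it is Artinian by Theorem~\ref{artinian}.

The completed perfection of $K(Y_a)$ is the perfect prismatic cohomology of $Y_a\times_{\overline A}(A_\infty/\xi)$.
Modulo $\xi$, it is the arc cohomology of the structure sheaf on the $p$-adic completion of this scheme \cite[Corollary 8.11]{BS}.
A proper hypercover is an arc hypercover.
Hence the natural map from $\Ainf(S_R)$ to the totalization of these perfections is an isomorphism modulo $\xi$, and so is an isomorphism.
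This defines a map $K_R\to\Ainf(S_R)$, and hence $\iota$.
Since $\RG_\n$ is unaffected by $(p,\xi)$-completion, we obtain (1).

For (2), the map $R\to K_R/\xi$ sends $\eta$ to a class whose two pullbacks to $A^{(1)}$ coincide.
Let $v$ be its image under $\partial$.
Then $p_1(v)$ and $p_2(v)$ are the images of one class under the connecting maps for $p_1(\xi)$ and $p_2(\xi)=wp_1(\xi)$.
Hence $p_2(v)=w^{-1}p_1(v)$.
\end{proof}

\section{Thresholds in Frobenius modules}\label{sec:thresholds}

We continue to use Notation~\ref{setup}.

\subsection{Rationality and a Frobenius relation}

In this subsection, we show that a class of weight $-1$ in an Artinian $F$-crystal has a rational threshold, and that a single finite relation accounts for this threshold.

\begin{definition}
A \emph{Frobenius module} is an $A_\infty$-module $M$ with a bijective $\phi$-semilinear endomorphism $\phi$.
The \emph{threshold} of $h\in M$ is
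\[
\theta(h):=\inf\{\lambda\in\Z[1/p]_{\ge0}\mid t^\lambda h=0\}.
\]
\end{definition}

We will use the following rules freely:
\begin{equation}\label{rules}
\begin{gathered}
\theta(\phi h)=p\,\theta(h),\qquad \theta(t^\lambda h)=\max\{\theta(h)-\lambda,0\},\\
\theta(r_1h_1+\dots+r_sh_s)\le\max\nolimits_j\theta(h_j).
\end{gathered}
\end{equation}

\begin{proposition}\label{key}
Let $V$ be an Artinian $F$-crystal, $M$ a Frobenius module, and $V\to M$ an $A$-linear $\phi$-equivariant map.
Let $h\in M$ be the image of an element $v$ of weight $-1$.
Assume that $h\ne0$ and $ph=th=0$, and put $c:=\theta(h)$.
\begin{enumerate}
\item The number $c$ is rational.
\item There are an integer $e\ge0$, a finite set $\Lambda$ of integers greater than $e$, elements $r_m\in A$, and a number $\mu\ge0$ such that
\begin{equation}\label{relation}
0\ne\phi^e(t^{\sigma_e}h)=\sum_{m\in\Lambda}r_m\,\phi^m(t^{\sigma_m}h),\qquad \sigma_m:=c-\frac{\mu}{p^m}.
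\end{equation}
The exponents that occur lie in $\Z[1/p]_{\ge0}$, and $\mu>0$ if $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $c=0$, put $M':=M$ and $\nu_e:=0$.
If $c>0$, put
\[
M':=M/\{h'\in M\mid\theta(h')=0\},\qquad \nu_e:=\lceil p^ec\rceil-1.
\]
Passing to $M'$ does not change thresholds.
In both cases, the elements $h_e:=t^{\nu_e}\phi^eh$ of $M'$ are killed by $p$ and $t$.

We first show that $H:=\sum_eAh_e$ is an Artinian $A$-module.
Since $p_2(\phi^ev)=\phi^e(w)^{-1}p_1(\phi^ev)$, the module $V':=\sum_eA\phi^ev$ is a subcrystal of $V$.
Its map to $M$ factors through the Artinian crystal $V'/pV'$.
Modulo $p$, we have $p_2(t)=wp_1(t)$ and $\phi(w)=w^p$.
Thus $t^\nu\phi^ev$ has weight $\nu-p^e$ in $V'/pV'$.
By Lemma~\ref{weights}, the subquotient
\[
\Bigl(\sum_eA\,t^{\nu_e}\phi^ev\Bigr)\Big/\Bigl(\sum_eA\,t^{\nu_e+1}\phi^ev\Bigr)
\]
of $V'/pV'$ is an Artinian $A$-module.
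It surjects onto $H$.
Being $\n$-power torsion, $H$ is therefore an Artinian module over $k[[x_1,\dots,x_n]]$.

If $c=0$, then the descending chain $\sum_{m\ge e}Ah_m$ stabilizes, which gives \eqref{relation} with $\mu=0$.
From now on we assume $c>0$.

Our proof of (1) adapts the argument of \cite{KLZ} and \cite{BMS} to the module $H$.
Put
\[
c_e:=\theta(h_e)=p^ec-\nu_e\in(0,1].
\]
Then $c_{e+1}=\tau(c_e)$, where $\tau(\lambda):=p\lambda-\lceil p\lambda\rceil+1$.
For $\alpha\in(0,1]$, put $H_\alpha:=\sum_{c_e\le\alpha}Ah_e$.
Every element of $H_\alpha$ has threshold at most $\alpha$.
Since $H$ is Artinian, the set $\{c_e\}$ contains no strictly decreasing sequence.
Its closure $\Omega$ is thus a compact well-ordered subset of $(0,1]$.

Suppose that $\{c_e\}$ is infinite.
The map $\tau$ is continuous and strictly increasing on a left neighbourhood $(\lambda-\varepsilon,\lambda]$ of each point $\lambda$.
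Hence $\tau$ preserves $\Omega$.
It also preserves the set $Z'$ of accumulation points of any closed $\tau$-stable subset $Z\subseteq\Omega$.
By compactness and Zorn's lemma, $\Omega'$ contains a minimal non-empty closed $\tau$-stable subset $Z$.
The least element of $Z$ is isolated, so $Z'\ne Z$.
Thus $Z'$ is empty and $Z$ is finite.
It follows that some $\tau$-periodic point $\alpha$ is a limit of numbers $c_e<\alpha$.

Write $q\alpha-a=\alpha$ with $q=p^s$ and $a\in\Z_{>0}$, and consider the $q$-linear operator $\Theta:=t^a\phi^s$.
If $c_e\le a/q$, then $\Theta h_e=0$.
If $a/q<c_e\le\alpha$, then $\Theta h_e=h_{e+s}$ and $c_{e+s}\le\alpha$.
So $\Theta$ preserves $H_\alpha$.
For $c_e<\alpha$, we have
\[
\theta(\Theta^jh_e)=\max\{\alpha-q^j(\alpha-c_e),\,0\},
\]
and hence $h_e$ is killed by a power of $\Theta$.
The Hartshorne--Speiser--Lyubeznik theorem says that one power of a $q$-linear operator on an Artinian $k[[x_1,\dots,x_n]]$-module kills all elements on which the operator is nilpotent (this is the Matlis dual of \cite[Proposition 2.14]{BB}).
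Therefore there is a single $j$ such that $\alpha-c_e\ge\alpha/q^j$ whenever $c_e<\alpha$.
This contradicts the choice of $\alpha$.
Hence $\{c_e\}$ is finite and $c$ is rational.

For (2), choose $e_0$ and $s\ge1$ such that $c_{e_0+js}=:\alpha$ is independent of $j\ge0$.
The descending chain $\sum_{j\ge j_0}Ah_{e_0+js}$ stabilizes.
This gives a relation $h_e=\sum_{m\in\Lambda}r_mh_m$ in $M'$, with $m>e$ and $c_m=c_e=\alpha$ for all $m\in\Lambda$.
Choose $\beta\in\Z[1/p]$ with $0<\beta<\alpha$.
After multiplication by $t^\beta$, the relation holds in $M$.
It then becomes \eqref{relation} with $\mu=\alpha-\beta$, and its left-hand side has threshold $\mu>0$.
\end{proof}

\subsection{Comparison with the perfectoid pure threshold}

In this subsection, we express $\ppt(R,p)$ as a threshold in a Frobenius module.
This needs an argument, because $S_R$ is not Cohen--Macaulay in general.

Fix $d\ge0$.
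For a perfectoid $R$-algebra $B$ with roots, we consider the Frobenius module and the connecting map
\[
\HH(B):=H^{d+1}_\n(\Ainf(B)),\qquad \partial\colon H^d_\m(B)\to\HH(B).
\]
We have $\partial(p^\lambda\eta)=t^\lambda\partial\eta$, and the kernel of $\partial$ is $H^d_\n(\Ainf(B))/\xi$.

\begin{lemma}\label{almost}
\begin{enumerate}
\item If $H^{d-1}_\m(B)=0$, then $\partial$ is injective.
\item If $B=S_R$, then the kernel of $\partial$ is killed by $p^\varepsilon$ for every $\varepsilon\in\Z[1/p]_{>0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H:=H^d_\n(\Ainf(B))$.
In case (1), the element $\xi$ acts injectively and locally nilpotently on $H$, so $H=0$.

In case (2), we must show that $t^\varepsilon H\subseteq\xi H$.
By Theorem~\ref{model}, every element of $H$ has the form $\phi^{-e}\iota(v)$ with $v\in V^d[p^s]$ for some $e$ and $s$.
The subcrystals $\xi^jV^d[p^s]$ stabilize as $j$ grows, say to $D$.
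Then $\xi D=D$.
For every $m$, some power of $\xi$ lies in $(\phi^m(\xi),p^s)$, so $\phi^m(\xi)D=D$ as well.
Since $t^{j+s}\in(\xi^j,p^s)$, for $m\gg0$ we have
\[
t^{\varepsilon p^m}\phi^{m-e}(v)\in D=\phi^m(\xi)D.
\]
Applying $\phi^{-m}\iota$, we obtain $t^\varepsilon\phi^{-e}\iota(v)\in\xi H$.
\end{proof}

\begin{proposition}\label{compare}
Assume that $R$ is $p$-torsion free, perfectoid pure, and quasi-Gorenstein of dimension $d$.
Let $\eta$ generate the socle of $H^d_\m(R)$.
Then $\ppt(R,p)$ is the threshold of $\partial\eta\in\HH(S_R)$.
\end{proposition}

\begin{proof}
For an $R$-algebra $B$ and $b\in B$, the map $R\to B$, $1\mapsto b$, is pure if and only if $b\eta\ne0$ in $H^d_\m(R)\otimes_RB=H^d_\m(B)$.
By Andr\'e's flatness lemma \cite[Theorem 7.14]{BS}, every perfectoid $B$ has a $p$-completely faithfully flat perfectoid extension $B'$ in which every monic polynomial has a root.
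The map $H^d_\m(B)\to H^d_\m(B')$ is injective.
A given $p^e$-th root of $p$ in $B$ extends to a compatible system in $B'$, and so it is the image of $p^{1/p^e}$ under some map $S_R\to B'$.
Hence
\[
\ppt(R,p)=\sup\{\lambda\mid p^\lambda\eta\ne0\text{ in }H^d_\m(S_R)\}.
\]
By Lemma~\ref{almost}(2), this number is $\theta(\partial\eta)$.
\end{proof}

\section{Rationality and the ascending chain condition}\label{sec:acc}

\subsection{Limits of thresholds}

In this subsection, we study sequences of thresholds computed in arbitrary perfectoid algebras.

\begin{notation}\label{sequence}
Fix integers $n\ge d\ge1$ and $\ell\ge1$.
For each $i\ge1$, suppose that we are given:
\begin{itemize}
\item a complete local ring $(R_i,\m_i,k_i)$ and elements $x_1,\dots,x_n\in R_i$ such that
\[
\m_i=(p,x_1,\dots,x_n),\qquad \m_i^\ell\subseteq(x_1,\dots,x_d);
\]
\item a perfectoid $R_i$-algebra $B_i$ with roots;
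\item a \v Cech class $\eta_i=[u_i/(x_1\cdots x_d)]\in H^d_{\m_i}(R_i)$, with $u_i\in R_i$, whose image in $H^d_{\m_i}(B_i)$ is killed by $p$.
\end{itemize}
Put $h_i:=\partial\eta_i\in\HH(B_i)$.
This element is killed by $p$ and $\xi$, and hence by $t$.

Fix a non-principal ultrafilter $\U$.
Let $M$ be the submodule of the ultraproduct $\prod_\U\HH(B_i)$ consisting of the elements killed by a power of $(p,t,x_1,\dots,x_n)$.
Put $h:=(h_i)\in M$.
Let $R$ be the completion of $\prod_\U R_i$ at its maximal ideal $(p,x_1,\dots,x_n)$.
Since this ideal is finitely generated, $R$ is Noetherian.
Its residue field $k=\prod_\U k_i$ is algebraically closed.
We apply Notation~\ref{setup} to $R$, and put $\eta:=[(u_i)/(x_1\cdots x_d)]\in H^d_\m(R)$.
\end{notation}

\begin{lemma}\label{limit}
There is a perfectoid $R$-algebra $B$ with roots such that $M$ is a module over $\Ainf(B)$ and a Frobenius module.
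Moreover, there is an $\Ainf(B)$-linear $\phi$-equivariant map $\HH(B)\to M$ that sends $\partial\eta$ to $h$.
\end{lemma}

\begin{proof}
Put $P_*:=\prod_\U\Ainf(B_i)$, and let $P$ be its completion at the ideal $(p,t,x_1,\dots,x_n)$, which we again call $\n$.
The $\delta$-structure extends to $P$ \cite[Lemma 2.17]{BS}.
Its Frobenius is bijective, because $\n$ and $\phi(\n)$ define the same topology on $P_*$.
Thus $(P,\xi)$ is a perfect prism over $(A,\xi)$.
By \cite[Theorem 3.10]{BS}, the ring $B:=P/\xi$ is perfectoid and $P=\Ainf(B)$.

The ring $B$ is derived $\n$-complete and reduced, so it is $\n$-adically complete \cite[Tag 0G3I]{Stacks}.
It is therefore the $\n$-adic completion of $\prod_\U B_i$, and it is an $R$-algebra with roots.
Since $P/\n^sP=P_*/\n^sP_*$ for all $s$, the ring $P$ acts on $M$.
The Frobenius of $M$ is bijective.

We have $\n^\ell P_*\subseteq(\xi,x_1,\dots,x_d)$.
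Hence
\[
\HH(B)=\varinjlim_sP/(\xi^s,x_1^s,\dots,x_d^s)=\varinjlim_sP_*/(\xi^s,x_1^s,\dots,x_d^s)=H^{d+1}_\n(P_*).
\]
The natural map from the last module to $\prod_\U\HH(B_i)$ has the required properties.
\end{proof}

\begin{theorem}\label{general}
In Notation~\ref{sequence}, assume that $\theta(h_i)$ converges to $c$.
Then $c$ is rational, and $\theta(h_i)\ge c$ for some $i$.
\end{theorem}

\begin{proof}
We may assume $c>0$.
We have $t^\lambda h=0$ if and only if $t^\lambda h_i=0$ for $\U$-almost all $i$.
Hence $\theta(h)=c$.
By Theorem~\ref{model} and Lemma~\ref{limit}, the element $h$ is the image of an element of weight $-1$ under
\[
V^{d+1}\to\HH(S_R)\to\HH(B)\to M.
\]
Thus Proposition~\ref{key} shows that $c$ is rational and gives a relation \eqref{relation} with $\mu>0$.

The coefficients of this relation matter only modulo a power of $\n$.
Therefore, for $\U$-almost all $i$, there are $r_{m,i}\in\Ainf(B_i)$ with
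\[
\phi^e(t^{\sigma_e}h_i)=\sum_{m\in\Lambda}r_{m,i}\,\phi^m(t^{\sigma_m}h_i).
\]
Suppose that $\delta_i:=c-\theta(h_i)$ is positive for all $i$.
Choose $i$ such that the relation holds and $p^e\delta_i<\mu$.
By \eqref{rules}, the left-hand side has threshold $\mu-p^e\delta_i>0$.
The right-hand side has threshold at most $\max\{\mu-p^{e+1}\delta_i,0\}$, which is smaller.
This is a contradiction.
\end{proof}

We next treat elements other than $p$.
If $g$ is an element of a perfectoid ring with chosen compatible $p$-power roots, put $z:=[g^\flat]$.
We define $\theta_z$ in the same way as $\theta$, with $z$ in place of $t$.
It satisfies the rules \eqref{rules} with $z$ in place of $t$.

\begin{theorem}\label{gap}
In Notation~\ref{sequence}, let $g_i\in\m_i$ have compatible $p$-power roots in $B_i$, and put $z_i:=[g_i^\flat]$.
If $\theta_{z_i}(h_i)$ converges to $1$, then $\theta_{z_i}(h_i)\ge1$ for some $i$.
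\end{theorem}

\begin{proof}
Let $B$ and $P=\Ainf(B)$ be as in Lemma~\ref{limit}.
Put $g:=(g_i)\in R$ and $z:=(z_i)\in P$, and let $\mathfrak z:=\bigcup_{\varepsilon>0}z^\varepsilon P$.
Since $P$ is reduced, $\mathfrak z$ is the colimit of copies of $P$ along the maps $z^{\varepsilon-\varepsilon'}$, as $\varepsilon$ decreases to $0$ in $\Z[1/p]$.
The same description holds modulo $p$.
Thus $\mathfrak z$ is flat, and the derived $(p,\xi)$-completion $P'$ of $P/\mathfrak z$ is a perfect prism.
The ring $P'/\xi$ is a quotient of $B$ and an algebra over $R/gR$.

Choose regular hypercovers of $\Spec R/gR$ and $\Spec R$ with a compatible map between them \cite[6.2.8]{Del}.
With the notation in the proof of Theorem~\ref{model}, let $K'$ be the fibre of $K_R\to K_{R/gR}$.
By the long exact sequence, $V:=H^{d+1}_\n(K')$ is an Artinian $F$-crystal.
The complex $K'$ maps to the fibre of $P\to P'$, which has the same local cohomology as $\mathfrak z$.
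We obtain $\phi$-equivariant maps
\[
V\to\mathfrak z\otimes_P\HH(B)\to\mathfrak z\otimes_PM.
\]
Send $\eta$ along $R\xrightarrow{g}gR\to K'/\xi$ and apply $\partial$.
As in Theorem~\ref{model}(2), the resulting element of $V$ has weight $-1$.
Since $z$ maps to $g$ in $B$, its image in the Frobenius module $\mathfrak z\otimes_PM$ is $h':=z\otimes h$.

By the description of $\mathfrak z$ as a colimit,
\begin{equation}\label{nonzero}
t^\sigma h'\ne0\quad\Longleftrightarrow\quad\lim\nolimits_\U\theta_{z_i}(t^\sigma h_i)\ge1.
\end{equation}
In particular $h'\ne0$, and Proposition~\ref{key} gives a relation \eqref{relation} for $h'$.
This relation holds at some stage of the colimit.
So, for some $\varepsilon>0$ and $\U$-almost all $i$, we have
\[
z_i^{p^e-\varepsilon}\phi^e(t^{\sigma_e}h_i)=\sum_{m\in\Lambda}r_{m,i}\,z_i^{p^m-\varepsilon}\phi^m(t^{\sigma_m}h_i).
\]

Suppose that $\theta_{z_i}(h_i)<1$ for all $i$.
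Then $\delta_i:=1-\theta_{z_i}(t^{\sigma_e}h_i)$ is positive.
Since $t^{\sigma_e}h'\neq0$, we have $\lim_\U\delta_i=0$ by \eqref{nonzero}.
Choose $i$ such that the relation holds and $p^e\delta_i<\varepsilon$.
The value of $\theta_{z_i}$ on the left-hand side is $\varepsilon-p^e\delta_i>0$.
Since $\sigma_m\ge\sigma_e$, its value on the right-hand side is at most $\max\{\varepsilon-p^{e+1}\delta_i,0\}$.
This is a contradiction.
\end{proof}

\subsection{Proofs of the main theorems}

It remains to put the rings of Theorems~\ref{thmA} and~\ref{thmB} in the form of Notation~\ref{sequence}.
We use the Brian\c con--Skoda theorem of \cite[Corollary B]{MMRS}: in a perfectoid pure ring, $\overline{J^{d+1}}\subseteq J$ for every ideal $J$ with $d$ generators.
If $R$ is a perfectoid pure complete local ring of dimension $d$ and $(x_1,\dots,x_d)$ is a minimal reduction of $\m$, this gives
\begin{equation}\label{bs}
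\m^{d+1}\subseteq(x_1,\dots,x_d).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $R_i$ be rings as in the statement such that $\ppt(R_i,p)$ converges to $c$.
Constant sequences are allowed.
Since $\Sigma_N\subseteq[0,1]$, it is enough to show that $c$ is rational and that the sequence is not strictly increasing.
After passing to a subsequence, all $R_i$ have the same dimension $d\le N$.

Choose a minimal reduction $(x_1,\dots,x_d)$ of $\m_i$, and append $N$ generators of $\m_i$.
The class $[1/(x_1\cdots x_d)]$ is non-zero by the monomial theorem, which is a form of the direct summand theorem \cite{And}.
The socle of $H^d_{\m_i}(R_i)$ is simple and essential.
Hence it is generated by a multiple $\eta_i=[u_i/(x_1\cdots x_d)]$ of this class, and $p\eta_i=0$.

By \eqref{bs}, we are in Notation~\ref{sequence} with $n=N+d$, $\ell=d+1$, and $B_i=S_{R_i}$.
Proposition~\ref{compare} gives $\ppt(R_i,p)=\theta(h_i)$.
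We conclude by Theorem~\ref{general}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $(R,\Delta)$ be one of the pairs, and let $d:=\dim R$.
The $p$-adic completion $B$ of $R^+$ is perfectoid, and $H^j_\m(B)=H^j_\m(R^+)$ vanishes for $j<d$ by \cite{Bha}.
Since $R\to R^+$ is pure, $R$ is Cohen--Macaulay and perfectoid pure.
Choose $x_1,\dots,x_d$ as in \eqref{bs}.

Put $\omega:=R(K_R)$, and write $r(K_R+\Delta)=-\operatorname{div}(\gamma)$.
The socle of the injective hull $H^d_\m(\omega)$ is generated by $[a/(x_1\cdots x_d)]$ for some $a\in\omega$.
The multiplication map $\omega\otimes_RR^+(\Delta)\to\gamma^{1/r}R^+$ is an isomorphism in codimension one, so it induces an isomorphism on $H^d_\m$.
Put
\[
u:=a\gamma^{-1/r}\in R^+,\qquad \eta:=[u/(x_1\cdots x_d)]\in H^d_\m(B).
\]
Then $u^r\in R$ and $p\eta=0$, and
\[
\ppt_+(R,\Delta;f)=\sup\{\lambda\mid f^\lambda\eta\ne0\}.
\]
By Lemma~\ref{almost}(1), we may compute this number on $\partial\eta\in\HH(B)$.

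The ring $R[u]$ is a complete local ring, generated as an $R$-module by $r$ elements.
Its maximal ideal $\m'$ has at most $N+1$ generators.
We also have $(\m')^r\subseteq\m R[u]$, and hence $(\m')^{r(d+1)}\subseteq(x_1,\dots,x_d)R[u]$.
So a sequence of pairs of constant dimension gives data $(R_i[u_i],B_i,\eta_i)$ as in Notation~\ref{sequence}.
Assertion (1) follows from Theorem~\ref{general}.

If (2) fails, then there are triples $(R_i,\Delta_i,f_i)$ of constant dimension whose thresholds are less than $c$ and converge to $c$.
Let $b$ be the denominator of $c$, and put $g_i:=f_i^c\in R_i^+$.
Then $g_i^b\in R_i$.
As above, the data $(R_i[u_i,g_i],B_i,\eta_i)$ are as in Notation~\ref{sequence}, with $\ell=rb(d+1)$.
We have
\[
\theta_{z_i}(h_i)=\ppt_+(R_i,\Delta_i;f_i)/c.
\]
These numbers are less than $1$ and converge to $1$, which contradicts Theorem~\ref{gap}.
\end{proof}

\begin{corollary}\label{multi}
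Let $R$ be a $p$-torsion free complete local ring that is a quasi-$F$-split complete intersection.
Then the multi-height of $R$ is pre-periodic.
\end{corollary}

\begin{proof}
Let $(h_0,h_1,\dots)$ be the multi-height.
The ring $R$ is perfectoid pure by \cite{YosA}.
By \cite[Theorem 2.5]{TY}, the non-terminating base $p$ expansion of $\ppt(R,p)$ has the digit $p-1$ in the places $h_0+\dots+h_j$, and the digit $p-2$ elsewhere.
This expansion is eventually periodic by Theorem~\ref{thmA}.
\end{proof}

\begin{remark}
Two questions are not settled here.
Theorem~\ref{thmB}(2) does not exclude an increasing sequence of thresholds $\ppt_+(R_i,\Delta_i;f_i)$ with an irrational limit.
We also do not know whether the bound on the embedding dimension in Theorem~\ref{thmA} can be replaced by a bound on the dimension.
We use this bound only to ensure that the limit ring in Notation~\ref{sequence} is Noetherian.
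\end{remark}

\begin{thebibliography}{MMRS25}

\bibitem[And18]{And} Y.~Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[AHLB23]{AHLB} J.~Ansch\"utz, B.~Heuer, and A.-C.~Le Bras, \emph{Hodge--Tate stacks and non-abelian $p$-adic Hodge theory of v-perfect complexes on rigid spaces}, arXiv:2302.12747.

\bibitem[Bha20]{Bha} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BL22a]{BLa} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BL22b]{BLb} B.~Bhatt and J.~Lurie, \emph{The prismatization of $p$-adic formal schemes}, arXiv:2201.06124.

\bibitem[BMP+24]{BMP} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Perfectoid pure singularities}, arXiv:2409.17965.

\bibitem[BM23]{BM} B.~Bhatt and A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi \textbf{11} (2023).

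\bibitem[BS22]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).

\bibitem[BB11]{BB} M.~Blickle and G.~B\"ockle, \emph{Cartier modules: finiteness results}, J. Reine Angew. Math. \textbf{661} (2011).

\bibitem[BMS09]{BMS} M.~Blickle, M.~Musta\c t\u a, and K.~E.~Smith, \emph{$F$-thresholds of hypersurfaces}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem[CPQ+25]{CPQ} H.~Cai, S.~Pande, E.~Quinlan-Gallego, K.~Schwede, and K.~Tucker, \emph{Plus-pure thresholds of some cusp-like singularities in mixed characteristic}, arXiv:2501.07528.

\bibitem[Del74]{Del} P.~Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[Elk73]{Elk} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{6} (1973).

\bibitem[ILO14]{ILO} L.~Illusie, Y.~Laszlo, and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

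\bibitem[KLZ09]{KLZ} M.~Katzman, G.~Lyubeznik, and W.~Zhang, \emph{On the discreteness and rationality of $F$-jumping coefficients}, J. Algebra \textbf{322} (2009).

\bibitem[MMRS25]{MMRS} L.~Ma, P.~M.~McDonald, Rebecca R.G., and K.~Schwede, \emph{The Brian\c con--Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, arXiv:2510.11540.

\bibitem[MS21]{MS} L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. \textbf{170} (2021).

\bibitem[Mel90]{Mel} L.~Melkersson, \emph{On asymptotic stability for sets of prime ideals connected with the powers of an ideal}, Math. Proc. Cambridge Philos. Soc. \textbf{107} (1990).

\bibitem[Sat21]{Sato} K.~Sato, \emph{Ascending chain condition for $F$-pure thresholds with fixed embedding dimension}, Int. Math. Res. Not. (2021).

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks project}.

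\bibitem[TY26]{TY} T.~Takamatsu and S.~Yoshikawa, \emph{Perfectoid pure thresholds of lifts of rational double points}, arXiv:2603.24926.

\bibitem[Tem17]{Tem} M.~Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. \textbf{186} (2017).

\bibitem[Yos25a]{YosA} S.~Yoshikawa, \emph{Computation method for perfectoid purity and perfectoid BCM-regularity}, arXiv:2502.06108.

\bibitem[Yos25b]{YosB} S.~Yoshikawa, \emph{A criterion for perfectoid purity and the rationality of thresholds}, arXiv:2510.19319.

\end{thebibliography}
\end{document}
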